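\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\numberwithin{equation}{section}

\begin{document}

\title[Small-time global controllability for NLS on $\mathbb T^d$]{Small-time global controllability for the nonlinear Schr\"odinger equation on $\mathbb T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the nonlinear Schr\"odinger equation on $\mathbb T^d$
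$$i\partial_t u+\Delta u=\pm|u|^{2p}u+h$$
can be steered exactly between any two states in $H^s$, in any time, by a control $h$ supported in any nonempty open set. This holds for all integers $d,p\geq1$ and all $s\geq 0$ above the scaling exponent. The proof is by homogenization.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the controlled nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}\tag{$NLS_h$}
\begin{cases}
i\partial_t u+\Delta u=\mu|u|^{2p}u+h\\
u(0)=u_0\in H^s(\T^d)
\end{cases}
\end{equation}
where $\T^d=(\R/2\pi\Z)^d$, $p\geq1$ is an integer and $\mu=\pm1$. The control $h$ must be supported in a given nonempty open set $\omega\subset\T^d$. We write $s_c=\frac d2-\frac1p$ for the scaling exponent.

In optics or in the theory of Bose gases, \eqref{NLS} describes a nonlinear wave to which one has access only through a small window. Since the speed of propagation is infinite, there is no evident lower bound on the time needed to prepare a prescribed state.

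For the linear equation there is indeed no such bound, by the work of Jaffard \cite{Jaffard} and Komornik \cite{Komornik}. In \cite{RZ1,RZ3}, Rosier and Zhang obtained the same conclusion for \eqref{NLS} when the initial and final states are small. Large states were treated by Dehman, G\'erard and Lebeau \cite{DGL}, for defocusing equations on compact surfaces, under a geometric control condition and a unique continuation hypothesis on $\omega$. In \cite{L1}, Laurent treated the cubic equation in $L^2(\T)$ with either sign, and in \cite{L2} the defocusing cubic equation on some manifolds of dimension three. These large data results first damp the solution until it is small, so the control time they provide grows with the size of the data. In \cite{Sarychev}, Sarychev proved approximate controllability on $\T^2$ by a force that has few Fourier modes but is not localized in space. In \cite{CXZ}, Coron, Xiang and Zhang controlled the density and the momentum of the one-dimensional cubic equation in small time, approximately and in the semiclassical limit.

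Whether large states can be joined in an arbitrarily short time is a well-known open problem; see \cite{L3,CXZ} for background. To our knowledge it was open even for the cubic equation on the circle. We answer it in the full subcritical range of regularities.

\begin{theorem}\label{main}
Let $d,p\geq1$ be integers, $\mu=\pm1$, and let $s\geq0$ satisfy $s>s_c$. Let $\omega\subset\T^d$ be nonempty and open, and let $T>0$. Then for all $u_0,u_1\in H^s(\T^d)$ there exists $h\in L^2([0,T];H^s(\T^d))$, supported in $[0,T]\times\omega$, such that the solution to \eqref{NLS} exists on $[0,T]$ and satisfies $u(T)=u_1$.
\end{theorem}

\begin{remark}
The theorem includes the cubic equation in $L^2(\T)$, $H^1(\T^2)$ and $H^1(\T^3)$. For $d\geq2$ it appears to be new even if $T$ may depend on the data, since it allows arbitrary $\omega$, the focusing sign, and energy-supercritical powers.
\end{remark}

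\begin{remark}
Without control, solutions on tori may blow up for either sign of $\mu$; see \cite{OT,OpenAI}. Taking $u_1=0$ shows that every such blow-up can be prevented from an arbitrarily small window, wherever the window lies.
\end{remark}

Our starting point is the homogenization argument of Ntekoume \cite{N} for the nonlinearity $g(nx)|u|^2u$. The oscillating part of that nonlinearity is not small, but it becomes small once the linear operator has been inverted. A perturbation argument then yields both the existence of the solution and its convergence to the solution of the averaged equation.

Equation \eqref{NLS} has no oscillating coefficient, so we create one. A wave $w$ of frequency $N$ reaches $\omega$ in time $O(N^{-1})$, and so its amplitude on the whole torus can be dictated from $\omega$. If $u=w+v$, then $v$ solves an equation whose nonlinearity has rapidly oscillating coefficients. The homogenized equation for $v$ contains a new term that acts \emph{outside} $\omega$. When $pd\geq2$, a resonance among three plane waves turns this term into a source. For the cubic equation on $\T$ there is no such resonance. In that case we use a single wave of amplitude $N^{1/2}$, and the new term is a uniform force that pushes the solution into the window.

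Several other ingredients have known antecedents. Passing through large auxiliary solutions is in the spirit of Coron's return method \cite{Coron}. Generating new directions through the nonlinearity is the method of Agrachev and Sarychev \cite{AS,Sarychev}, and short large pulses are used for this purpose in \cite{GHM}. The resonances we need appear in \cite{CKSTT,CDS,GT}; in particular, \cite{CDS} creates the zero mode from oscillating data. Chapouly \cite{Chapouly} used a spatially uniform force, given as an additional control, for the KdV equation. The norms in the proof of Lemma~\ref{stab} are modeled on those of Haberman and Tataru \cite{HT}.

We use two results on controllability.

\begin{theorem}[Linear control, \cite{RZ3}]\label{linear}
Let $\omega\subset\T^d$ be nonempty and open, $T>0$ and $s\geq0$. There is a bounded linear map $\mathcal C:H^s\to L^2([0,T];H^s)$ such that $\mathcal Cf$ is supported in $[0,T]\times\omega$ and the solution to $i\partial_tu+\Delta u=\mathcal Cf$, $u(0)=f$, vanishes at time $T$.
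\end{theorem}

\begin{theorem}[Laurent, \cite{L1}]\label{laurent}
Let $d=p=1$, let $\omega\subset\T$ be nonempty and open, $T>0$ and $s\geq0$. There is $\delta_0>0$ such that for every $u_0\in H^s$ with $\|u_0\|_{L^2}<\delta_0$ there is $h\in C([0,T];H^s)$, supported in $[0,T]\times\omega$, for which the solution to \eqref{NLS} vanishes at time $T$.
\end{theorem}

Section 2 contains a multilinear estimate that is uniform in the frequencies of the oscillating coefficients. In Section 3 we invert the linear operator at high frequency, modulo terms supported in $\omega$, and prove a stability result near a large plane wave. Theorem~\ref{main} is proved in Section 4. Section 5 treats polynomial nonlinearities and boundary control.

\subsection{A further question}
We make essential use of plane waves. It would be interesting to know whether Theorem~\ref{main} holds on every compact manifold under the geometric control condition, where the auxiliary waves would develop caustics. We also leave open the endpoint $s=s_c$, and we make no attempt to estimate the size of the control.

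\section{Preliminaries}

We write $L=i\partial_t+\Delta$ and $F(u)=\mu|u|^{2p}u$, and we denote the spacetime Fourier transform by $\tilde u(\sigma,\xi)$. For $\kappa\in\Z^d$, the Bourgain space centered at $\kappa$ has norm
$$\|u\|_{X^{s,b}_\kappa}=\big\|\langle\xi-\kappa\rangle^s\langle\sigma+|\xi|^2\rangle^b\,\tilde u\big\|_{L^2_\sigma\ell^2_\xi}.$$
As a set it does not depend on $\kappa$. We omit $\kappa$ when $\kappa=0$, and $X^{s,b}_\kappa(I)$ is the space of restrictions to a time interval $I$.

We recall some standard facts; see \cite{Tao}. Let $\frac12<b\leq1$. Then $X^{s,b}\subset C_tH^s_x$. Fix $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$ and set
$$\mathcal S(f,G)=\psi(t)\Big(e^{it\Delta}f-i\int_0^te^{i(t-t')\Delta}G(t')\,dt'\Big).$$
Then
\begin{equation}\label{duhamel}
\|\mathcal S(f,G)\|_{X^{s,b}}\lesssim\|f\|_{H^s}+\|G\|_{X^{s,b-1}}.
\end{equation}
When $d=1$, Bourgain's embedding $X^{0,3/8}\subset L^4_{t,x}$ from \cite{Bourgain} and the bound $\|1_Iu\|_{X^{s,3/8}}\lesssim|I|^{1/16}\|u\|_{X^{s,7/16}}$ give, for $s\geq0$ and $|I|\leq1$,
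\begin{equation}\label{tri}
\|1_I\,u_1\bar u_2u_3\|_{X^{s,-3/8}}\lesssim|I|^{3/16}\prod_{j=1}^3\|u_j\|_{X^{s,7/16}}.
\end{equation}

\begin{definition}[Trajectory]
A solution to \eqref{NLS} on a compact interval $I$ is a distributional solution that belongs to $X^{s,b}(I)$ for some $b>\frac12$. It is a \emph{trajectory} if $h=Lu-F(u)$ lies in $L^2(I;H^s)$ and is supported in $I\times\omega$.
\end{definition}

Solutions are determined by $u_0$ and $h$, by \eqref{tri} and Lemma~\ref{multi} below. Trajectories with matching endpoint values may be concatenated. If $u$ is a trajectory, so is $\overline{u(T-t)}$.

\begin{lemma}[Strichartz estimates, \cite{Bourgain,BD}]\label{strich}
Let $r\geq r_0:=\frac{2(d+2)}d$, $\beta>\frac12$, $\eps>0$ and $|I|\leq1$. If the spatial frequencies of $u$ lie in a cube of side $K\geq1$, with any center, then
$$\|u\|_{L^r(I\times\T^d)}\lesssim K^{\frac d2-\frac{d+2}r+\eps}\|u\|_{X^{0,\beta}}.$$
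\end{lemma}

In the next lemma $u^+=u$ and $u^-=\bar u$. Note that $pd\geq2$ means $s_c\geq0$, and excludes only $d=p=1$.

\begin{lemma}[Multilinear estimate]\label{multi}
Let $pd\geq2$ and $s>s_c$. There are $\theta>0$ and $0<b'<\frac12<b$ with $b+b'<1$ such that the following holds. Let $1\leq m\leq2p+1$, let $\alpha(t)$ be supported in an interval of length $\tau\leq1$, and let $\kappa_0=\kappa_*+\sum_{j=1}^m\pm_j\kappa_j$ with $\kappa_*,\kappa_j\in\Z^d$. Then
$$\Big\|\alpha(t)e^{i\kappa_*\cdot x}\prod_{j=1}^mu_j^{\pm_j}\Big\|_{X^{s,-b'}_{\kappa_0}}\lesssim\tau^{1-\frac m{2p+1}+\theta}\|\alpha\|_{L^\infty}\prod_{j=1}^m\|u_j\|_{X^{s,b'}_{\kappa_j}},$$
with a constant depending only on $d,p,s$.
\end{lemma}

\begin{proof}
Assume $|\alpha|\leq1$. By duality we must bound
$$\Lambda=\iint\alpha\,e^{i\kappa_*\cdot x}\,\bar u_0\prod_{j=1}^mu_j^{\pm_j}\,dx\,dt,\qquad u_0\in X^{-s,b'}_{\kappa_0}.$$
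Suppose first that $u_j$ has frequencies $\langle\xi_j-\kappa_j\rangle\sim K_j$, with $K_j$ dyadic and $K_1\geq\dots\geq K_m$. Only frequencies with $\xi_0-\kappa_0=\sum\pm_j(\xi_j-\kappa_j)$ contribute. Hence $K_0\lesssim K_1$. Moreover, if $m\geq2$ and we split $u_0,u_1$ into frequency cubes of side $K_2$, each cube of one interacts with $O(1)$ cubes of the other.

Put $\vartheta=\frac{m-1}{2p}$. Place $u_2,\dots,u_m$ in $L^{p(d+2)}_{t,x}$; here $p(d+2)\geq r_0$, and the exponent in Lemma~\ref{strich} is $s_c+\eps$. Place the pieces of $u_0,u_1$ in the mixed norm that interpolates $L^\infty_tL^2_x$ and $L^{r_0}_{t,x}$ with weights $1-\vartheta$ and $\vartheta$. Since $\frac2{r_0}+\frac{2p}{p(d+2)}=1$, the reciprocal exponents add up to $1$ in space and to $\vartheta$ in time. H\"older's inequality and Cauchy--Schwarz over the cubes give, for all $\beta>\frac12$ and $\eps>0$,
\begin{equation}\label{A}
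|\Lambda|\lesssim\tau^{1-\vartheta}\prod_{j\geq2}K_j^{s_c+\eps}\prod_{j\geq0}\|u_j\|_{X^{0,\beta}}.
\end{equation}
For $m=1$ this holds without any splitting. On the other hand, Bernstein's inequality and the embedding $X^{0,\beta_1}\subset L^{4p+4}_tL^2_x$, where $\beta_1=\frac12-\frac1{4p+4}$, give
\begin{equation}\label{B}
|\Lambda|\lesssim\tau^{\frac12}\prod_{j\geq2}K_j^{d/2}\prod_{j\geq0}\|u_j\|_{X^{0,\beta_1}}.
\end{equation}

We interpolate, with weight $\nu$ on \eqref{B}. Since $1-\vartheta>1-\frac m{2p+1}$ for $m\leq2p$, we can choose $\nu,\eps,\theta>0$ so small that, for every $m$,
$$s':=(1-\nu)(s_c+\eps)+\tfrac{\nu d}2<s,\qquad(1-\nu)(1-\vartheta)+\tfrac\nu2\geq1-\tfrac m{2p+1}+\theta.$$
Next choose $\beta>\frac12$ with $b':=(1-\nu)\beta+\nu\beta_1<\frac12$, and any $b\in(\frac12,1-b')$. The sums over $K_2,\dots,K_m$ converge because $s'<s$. The sum over $K_0\lesssim K_1$ carries the factor $(K_0/K_1)^s$ with $s>0$, and is bounded by Schur's test.
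\end{proof}

Whenever $pd\geq2$, we fix these $\theta,b,b'$ and put $\delta=1-b-b'>0$.

\begin{lemma}[Small data]\label{small}
Let $pd\geq2$, $s>s_c$ and $0<T\leq1$. There is $\delta_0>0$ such that every $u_0$ with $\|u_0\|_{H^s}<\delta_0$ is joined to $0$ by a trajectory on $[0,T]$.
\end{lemma}

\begin{proof}
We argue as in \cite{RZ3}. Let $h(u)=\mathcal C\big(u_0-i\int_0^Te^{-it\Delta}F(u)\,dt\big)$. By \eqref{duhamel} and Lemma~\ref{multi}, the map $u\mapsto\mathcal S(u_0,1_{[0,T]}(F(u)+h(u)))$ is a contraction on a small ball of $X^{s,b}$ when $u_0$ is small. Its fixed point vanishes at time $T$ by Theorem~\ref{linear}.
\end{proof}

\section{Absorption and stability}

Call $q\in\R^d\setminus\{0\}$ \emph{good} if for every $x\in\T^d$ there is $r>0$ with $x+2rq\in\omega$. Our first lemma inverts $L$, with a gain, on functions that oscillate rapidly in a good direction. The gain on the non-resonant part comes from integration by parts, as in \cite{N}. The resonant part is carried into $\omega$ and absorbed by the control.

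\begin{lemma}[Absorption]\label{absorb}
Let $pd\geq 2$, let $q\in\Z^d$ be good, and let $N\geq1$ be an integer. There are linear operators $\mathcal K,\mathcal H,\mathcal R$ on $X^{s,-b'}_{Nq}$ such that
$$L\mathcal KG=G+\mathcal HG-\mathcal RG$$
and, with constants independent of $N$:
\begin{enumerate}
\item $\|\mathcal KG\|_{X^{s,b}_{Nq}}\lesssim N^{-\delta}\|G\|_{X^{s,-b'}_{Nq}}$.
\item $\mathcal HG\in L^2_tH^s_x$ is supported in $\R\times\omega$.
\item $\|\mathcal RG\|_{X^{s,-b'}}\lesssim N^{-j}\|G\|_{X^{s+j,-b'}_{Nq}}$ for $j=0,1$.
\item If $G$ is supported in $t_0\leq t\leq t_1$, then $\mathcal KG$ is supported in $t_0\leq t\leq t_1+C/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty([0,\infty))$ equal to $1$ near $0$, define
\begin{align*}
\mathcal D_\eta G(t)&=-i\int_0^\infty\eta(Nt')e^{it'\Delta}G(t-t')\,dt',\\
\mathcal M_\eta G(t)&=-\int_0^\infty N\eta'(Nt')e^{it'\Delta}G(t-t')\,dt'.
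\end{align*}
Then $L\mathcal D_\eta=1-\mathcal M_\eta$. Both operators are spacetime Fourier multipliers. Integration by parts bounds the symbols of $\mathcal D_\eta$ and $N^{-1}\mathcal M_\eta$ by $C(N+|\sigma+|\xi|^2|)^{-1}$. Thus, for any center $\kappa$,
\begin{equation}\label{DM}
\begin{gathered}
\|\mathcal D_\eta\|_{X^{s,-b'}_\kappa\to X^{s,b}_\kappa}\lesssim N^{-\delta},\qquad
\|\mathcal D_\eta\|_{X^{s,0}_\kappa\to X^{s,b}_\kappa}\lesssim N^{b-1},\\
\|\mathcal M_\eta\|_{X^{s,-b'}_\kappa\to X^{s,0}_\kappa}\lesssim N^{b'}.
\end{gathered}
\end{equation}

Since $q$ is good and $\T^d$ is compact, there are a finite smooth partition of unity $\{\rho_j\}_{j\geq1}$, nondegenerate compact intervals $I_j\subset(0,\infty)$, and a compact set $\Sigma\subset\omega$ such that
$$\supp\rho_j+2rq\subset\Sigma\quad\text{for all }r\in I_j.$$
Choose smooth $\eta_j$ equal to $1$ to the left of $I_j$ and to $0$ to its right. Choose $\chi\in C_c^\infty(\omega)$ equal to $1$ near $\Sigma$. Let $c_0>0$ be so small that $\chi=1$ within distance $2rc_0$ of $\Sigma$ for all $r\in\bigcup I_j$, and let $P$ be the projection onto the frequencies $|\xi-Nq|\leq c_0N$. Set
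$$G_1=\mathcal M_{\eta_1}PG,\qquad G_2=\sum_j\mathcal M_{\eta_j}(\rho_jG_1),\qquad\mathcal KG=\mathcal D_{\eta_1}PG+\sum_j\mathcal D_{\eta_j}(\rho_jG_1).$$
Then $L\mathcal KG=PG-G_2$. This is the required identity, with
$$\mathcal HG=-\chi G_2,\qquad\mathcal RG=(1-P)G+(1-\chi)G_2.$$
Multiplication by $\rho_j$ is bounded on $X^{s,0}_\kappa$ uniformly in $\kappa$. So (1) and (2) follow from \eqref{DM}, while (4) is clear from the definitions.

On the range of $1-P$ we have $N+\langle\xi\rangle\lesssim\langle\xi-Nq\rangle$, which proves (3) for $(1-P)G$. For the other term it suffices to show that, for every $k$,
\begin{equation}\label{prop}
\|(1-\chi)e^{i(r/N)\Delta}\rho_jP\|_{L^2\to H^s}\lesssim_kN^{-k}\quad\text{uniformly in }r\in I_j.
\end{equation}
Let $t=r/N$ and $|\xi-Nq|\leq c_0N$. We have
$$e^{it\Delta}(\rho_je^{i\xi\cdot x})=e^{i\xi\cdot x-i|\xi|^2t}(e^{it\Delta}\rho_j)(x-2t\xi).$$
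By Taylor's formula, $e^{it\Delta}\rho_j=\sum_{l<k}(it\Delta)^l\rho_j/l!+O(N^{-k})$ in every Sobolev norm. After translation by $2t\xi$, the sum is supported where $\chi=1$. There are $O(N^d)$ such $\xi$, all of size $O(N)$, and $k$ is arbitrary. This proves \eqref{prop}.
\end{proof}

The second lemma is for $d=p=1$. Let $J=[-\pi,\pi]\subset\R$; no boundary conditions will be imposed on $J$. For real $a\in C_c^\infty((0,T))$ and real $E\in C^\infty([0,T])$, put
\begin{equation}\label{G}
\begin{gathered}
\phi=Nx-N^2t,\qquad B=a(t)e^{i\mu a(t)^2x/2},\\
\mathcal G(u)=\mu\big(|u|^2-2Na^2\big)u+E(t)xu.
\end{gathered}
\end{equation}
Near the wave $N^{1/2}Be^{i\phi}$, Gronwall's inequality would lose a factor $e^{CN}$. We show that the loss is at most polynomial.

\begin{lemma}[Stability]\label{stab}
For each $T>0$ there is $a_0>0$, depending only on $T$, with the following property. Let $\|a\|_{C^3}\leq a_0$. Let $V$ and $U_N$ be smooth on $[0,T]\times[-4,4]$, with $V$ independent of $N$, and suppose that
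$$U_N=N^{\frac12}Be^{i\phi}+V+O_{L^\infty}(N^{-\frac12}),\qquad\|LU_N-\mathcal G(U_N)\|_{L^2([0,T]\times J)}\lesssim N^{-3}.$$
Then for large $N$ there is a smooth solution to $Lu_N=\mathcal G(u_N)$ on $[0,T]\times J$ such that $u_N(0)=U_N(0)$ and $\sup_t\|u_N-U_N\|_{L^2(J)}\lesssim N^{-2}$.
\end{lemma}

\begin{proof}
Fix a real $\chi\in C_c^\infty((-4,4))$ equal to $1$ on $J$. Let $\mathcal V=\chi\mathcal G'(U_N)$ for $t\in[0,T]$, and $\mathcal V=0$ for other $t$. The hypothesis on $U_N$ gives
\begin{equation}\label{V}
\mathcal Vf=\mu N\chi B^2e^{2i\phi}\bar f+2\mu N^{\frac12}\chi\big(B\bar Ve^{i\phi}f+\bar BVe^{-i\phi}f+BVe^{i\phi}\bar f\big)+\mathcal V_0f,
\end{equation}
where $|\mathcal V_0f|\lesssim|f|$ uniformly in $N$. The coefficients $\chi B^2$, $\chi BV$, $\chi B\bar V$ belong to $C_c^\infty(\R^2)$.

\emph{The linear estimate.} Let $g\in L^2$ be supported in $[0,T]\times[-4,4]$. Let $r\in C_tL^2_x$ solve $Lr=\mathcal Vr+g$ on $\R\times\R$, with $r=0$ for $t\leq0$. We claim that, uniformly in $N$,
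\begin{equation}\label{lin}
\|r\|_{L^2([0,T]\times[-4,4])}\lesssim\|g\|_{L^2}.
\end{equation}
For $\lambda\geq1$ define
$$\mathfrak m(\sigma,\xi)=\lambda+|\xi|+|\sigma+\xi^2|,\qquad\|f\|_\pm=\|\mathfrak m^{\pm1/2}\tilde f\|_{L^2(\R^2)}.$$
The function $e^{-\lambda t}r$ lies in $L^2(\R^2)$ and solves $(L+i\lambda)(e^{-\lambda t}r)=\Psi$, where $\Psi=e^{-\lambda t}(\mathcal Vr+g)\in L^2$ is supported in $|x|\leq4$. After a Fourier transform in time, $e^{-\lambda t}r$ is the convolution in $x$ of $\Psi$ with $e^{ik|x|}/(2ik)$, where $k^2=-\sigma+i\lambda$ and $\Im k>0$.

Multiply this kernel by a fixed smooth cutoff equal to $1$ on $[-8,8]$, and call the result $K$. Convolution with $K$ produces a function $f$ that equals $e^{-\lambda t}r$ for $|x|\leq4$. We have $\|K\|_{L^1}\lesssim|k|^{-1}$, and $(\partial_x^2+k^2)K$ is a measure of mass $O(1)$. Since $|\xi|\leq|k|+|k^2-\xi^2|^{1/2}$ and $|k^2-\xi^2|\geq\lambda\geq 1$, it follows that
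$$|\hat K(\xi)|\lesssim\big(|k|+|k^2-\xi^2|\big)^{-1}\lesssim\mathfrak m^{-1}.$$
Therefore, with an absolute constant $C_0$,
\begin{equation}\label{res}
\|f\|_+\leq C_0\|\Psi\|_-\leq C_0\big(\|\mathcal Vf\|_-+\|g\|_{L^2}\big)<\infty.
\end{equation}

The map $f\mapsto e^{2i\phi}\bar f$ sends the frequency $(\sigma,\xi)$ to $(\sigma',\xi')=(-2N^2-\sigma,2N-\xi)$, and
$$(\sigma+\xi^2)+(\sigma'+\xi'^2)=2(\xi-N)^2.$$
If $|\xi-N|\geq N/2$, one of the two summands is at least $N^2/4$. Otherwise $|\xi|,|\xi'|\geq N/2$. In both cases $\mathfrak m(\sigma,\xi)\mathfrak m(\sigma',\xi')\geq N^2/4$. For the maps $f\mapsto e^{\pm i\phi}f$ and $f\mapsto e^{i\phi}\bar f$, one of $|\xi|,|\xi'|$ is at least $N/2$, so the product of the weights is at least $\lambda N/2$. Hence
$$N\|e^{2i\phi}\bar f\|_-\leq2\|f\|_+,\qquad N^{\frac12}\big(\|e^{\pm i\phi}f\|_-+\|e^{i\phi}\bar f\|_-\big)\lesssim\lambda^{-\frac12}\|f\|_+.$$
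Also $\|\mathcal V_0f\|_-\lesssim\lambda^{-1}\|f\|_+$. Finally, the inequality
$$\mathfrak m(\sigma+\sigma_1,\xi+\xi_1)\lesssim\langle\sigma_1\rangle\langle\xi_1\rangle^2\mathfrak m(\sigma,\xi)$$
shows that $\|cf\|_-\lesssim\|c\|_{H^3(\R^2)}\|f\|_-$ with an absolute constant. From \eqref{V} we obtain
$$\|\mathcal Vf\|_-\leq\big(C_1\|\chi B^2\|_{H^3}+C_2\lambda^{-\frac12}\big)\|f\|_+,$$
where $C_1$ is absolute and $C_2$ is independent of $N$ and $\lambda$. Choose $a_0=a_0(T)$ so that $C_0C_1\|\chi B^2\|_{H^3}\leq\frac14$, and then $\lambda$ so that $C_0C_2\lambda^{-1/2}\leq\frac14$. Now \eqref{res} gives \eqref{lin}.

\emph{The nonlinear estimate.} Let $e$ be $LU_N-\mathcal G(U_N)$ times a smooth cutoff that equals $1$ on $J$ and is supported so close to $J$ that $\|e\|_{L^2}\lesssim N^{-3}$. Consider the problem on the line
$$Lr=\chi\big[\mathcal G(U_N+r)-\mathcal G(U_N)\big]-e,\qquad r(0)=0.$$
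Its coefficients are smooth and compactly supported in $x$, and its nonlinearity is at most cubic. By the subcritical $L^2$ theory and persistence of regularity (see \cite{Tao}), it has a smooth solution for as long as $\|r(t)\|_{L^2}$ stays bounded.

Let $y(t)$ be the norm of $r$ in $L^\infty_tL^2_x\cap L^6_{t,x}$ on $[0,t]\times\R$. Then $g=1_{[0,t]}(Lr-\mathcal Vr)$ obeys $\|g\|_{L^2}\lesssim N^{-3}+N^{1/2}y^2+y^3$. The Strichartz inequality on the line, the bound $|\mathcal Vr|\lesssim N|\chi r|$ and \eqref{lin} give
$$y\lesssim N\|g\|_{L^2}\lesssim N^{-2}+N^{\frac32}y^2+Ny^3.$$
By continuity, $y\lesssim N^{-2}$ up to time $T$ when $N$ is large. We take $u_N=U_N+r$.
\end{proof}

\section{Proof of Theorem 1.1}

In view of Lemma~\ref{small} and Theorem~\ref{laurent}, the task is to bring an arbitrary state close to zero in a short time.

\subsection{The case $pd\geq2$}
We first choose the auxiliary waves.

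\begin{lemma}\label{waves}
Let $M\geq1$. There is a set $\mathcal Q=\{q_1,q_2,q_1+q_2\}$ of three nonzero vectors in $\Z^d$ such that:
\begin{enumerate}
\item Every nonzero sum of at most $M$ elements of $\pm\mathcal Q$ is good.
\item For $W=\sum_{q\in\mathcal Q}e^{i(Nq\cdot x-N^2|q|^2t)}$, the spatial mean of $|W|^{2p}W$ is a finite sum $\sum_{l\in\Z}\gamma_le^{ilN^2t}$, with $\gamma_l$ independent of $N$ and $\gamma_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient $\gamma_0$ counts the $(2p+1)$-tuples in $\mathcal Q$ for which the alternating sum of the vectors and that of their squared lengths both vanish. Such a tuple can be lengthened by appending a pair $(q,q)$.

If $d=1$, then $p\geq2$ and every nonzero number is good. We take $\mathcal Q=\{1,3,4\}$ and use the tuple $(1,3,1,3,4)$.

Let $d\geq2$. The good vectors form a cone, which is open by compactness of $\T^d$. It has full measure, since by Kronecker's theorem it contains every vector with rationally independent coordinates. Consider the rotations $O\in SO(d)$ such that $O(n_1e_1+n_2e_2)$ is good for all integers $|n_1|,|n_2|\leq M$, not both zero. They form an open set of full measure. Rotations with rational entries are dense, by the Cayley transform, so this set contains one. Let $q_1,q_2$ be $Oe_1,Oe_2$ times a common positive denominator. Then (1) holds. Since $q_1\perp q_2$, the tuple $(q_1,q_1+q_2,q_2)$ gives (2).
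\end{proof}

\begin{proposition}\label{kick}
Let $pd\geq2$, $s>s_c$, $f\in H^s$, $\zeta\in\C$, $k\in\Z^d$ and $\eps>0$. There is a trajectory on an interval $[0,t_1]$, $0<t_1<\eps$, with $u(0)=f$ and
$$\|u(t_1)-f-\zeta e^{ik\cdot x}\|_{H^s}<\eps.$$
\end{proposition}

\begin{proof}
It suffices to treat $k=0$. Indeed, we may apply that case to $e^{-ik\cdot x}f$, with a smaller $\eps$ and a window $\omega'\Subset\omega$, and pass to $e^{i(k\cdot x-|k|^2t)}u(t,x-2kt)$. The new control is supported in $\omega'+2kt$, which lies in $\omega$ for small $t$.

Fix an integer $M$ with
\begin{equation}\label{M}
(M-2p-1)\frac{\delta}{4p+2}\geq s+1,
\end{equation}
and take $\mathcal Q$ from Lemma~\ref{waves}. For $n\in\Z q_1+\Z q_2$, let $\ell(n)$ be the least number of elements of $\pm\mathcal Q$ with sum $n$. Put $\Gamma=\{n:1\leq\ell(n)\leq M\}$. For $n\in\Gamma$, let $\mathcal K_n,\mathcal H_n,\mathcal R_n$ be the operators of Lemma~\ref{absorb}. We will take $\tau<\frac12$ small, and then $N$ large. Constants are independent of $N$, and they are independent of $\tau$ unless written $C_\tau$. Let $I=[0,2\tau]$.

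\emph{Step 1: the homogenized source.} Fix $0\leq\varphi\in C_c^\infty((0,1))$ with $\int\varphi^{2p+1}=1$, and $A\in\C$ with $-i\gamma_0F(A)=\zeta$. Set
$$a(t)=\tau^{-\frac1{2p+1}}A\varphi(t/\tau),\qquad w_q=a(t)e^{i(Nq\cdot x-N^2|q|^2t)}\quad(q\in\mathcal Q),$$
and $w_n=0$ for $n\notin\mathcal Q$. Define
$$c(t)=-i\sum_l\gamma_l\int_0^tF(a(t'))e^{ilN^2t'}\,dt'.$$
Then $Lc$ is the spatial mean of $F(\sum w_q)$, and $|c|\lesssim1$. Integrating by parts in the terms with $l\neq0$ gives
\begin{equation}\label{c}
|c(2\tau)-\zeta|\leq C_\tau N^{-2}.
\end{equation}

\emph{Step 2: the system.} We look for
$$u=U_0+\sum_{n\in\Gamma}U_n,\qquad U_0=c+v,\qquad U_n=w_n+z_n,$$
with $v\in X^{s,b}$ and $z_n\in X^{s,b}_{Nn}$. Then $1_IF(u)=\sum_nF_n$, where
$$F_n=\mu1_I\sum_{n_1-n_2+\dots+n_{2p+1}=n}U_{n_1}\overline{U_{n_2}}\cdots U_{n_{2p+1}}.$$
All these sums are finite. For $n\in\Gamma$ put $G_n=F_n-Lw_n$, and let
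$$\mathcal N=F_0-Lc+\sum_{n\in\Gamma}\mathcal R_nG_n+\sum_{\ell(n)>M}F_n.$$
We will solve
\begin{equation}\label{system}
v=\mathcal S(f,\mathcal N),\qquad z_n=\mathcal K_nG_n\quad(n\in\Gamma).
\end{equation}
For a solution of \eqref{system}, Lemma~\ref{absorb} gives, on $I$,
$$Lu=Lc+\mathcal N+\sum_{n\in\Gamma}\big(F_n+\mathcal H_nG_n-\mathcal R_nG_n\big)=F(u)+\sum_{n\in\Gamma}\mathcal H_nG_n.$$
So $u$ is a trajectory. By Lemma~\ref{absorb}(4) and continuity in time, $z_n(0)=0$, and hence $u(0)=f$.

\emph{Step 3: contraction.} Let $\varrho=N^{\delta/(4p+2)}$ and
$$\|(v,z)\|=\|v\|_{X^{s,b}}+\sum_{n\in\Gamma}\varrho^{\ell(n)}\|z_n\|_{X^{s,b}_{Nn}}.$$
We work on the closed unit ball $\mathcal B$ centered at $(\mathcal S(f,0),0)$. Expand $F_n$ into monomials in $c,w_q,v,z_{n'}$ and their conjugates. Write $F_n=F_n^\flat+F_n^\sharp$, where $F_n^\flat$ collects the monomials containing neither $v$ nor $z$.

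Consider a monomial with $m\geq1$ factors $v$ or $z_{n'}$. The product of its other factors has the form $\alpha(t)e^{i\kappa_*\cdot x}$, with $\alpha$ supported in $I$ and $|\alpha|\lesssim\tau^{-1+m/(2p+1)}$. By Lemma~\ref{multi} and the subadditivity of $\ell$, on $\mathcal B$ we have
\begin{equation}\label{sharp}
\sum_n\|F_n^\sharp\|_{X^{s,-b'}_{Nn}}\lesssim\tau^\theta,\qquad\sum_n\varrho^{\ell(n)}\|F_n^\sharp\|_{X^{s,-b'}_{Nn}}\lesssim\varrho^{2p+1}=N^{\frac\delta2}.
\end{equation}
In the second bound, each factor $w_q$ costs one power of $\varrho$. By multilinearity, the same bounds hold for the Lipschitz constants on $\mathcal B$.

The terms $F_n^\flat$ and $Lw_n$ do not depend on $(v,z)$. They vanish for $\ell(n)>2p+1$, and have the form $\alpha(t)e^{iNn\cdot x}$ with $\|\alpha\|_{L^2}\leq C_\tau$. Thus
\begin{equation}\label{flat}
\|F_n^\flat-Lw_n\|_{X^{s+1,-b'}_{Nn}}\leq C_\tau.
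\end{equation}
Every monomial left in $F_0^\flat-Lc$ contains $c$ or $\bar c$. So $F_0^\flat-Lc$ is a function of $t$, supported in $I$, of size $O(\tau^{-2p/(2p+1)})$. Lemma~\ref{multi} with $m=1$ and $u_1=\psi(t)$ gives
$$\|F_0^\flat-Lc\|_{X^{s,-b'}}\lesssim\tau^\theta.$$
Moving the center from $Nn$ to $0$ costs $O(N^s)$. Hence \eqref{M} and \eqref{sharp} give
$$\sum_{\ell(n)>M}\|F_n\|_{X^{s,-b'}}\lesssim N^s\varrho^{2p+1-M}\leq N^{-1}.$$
Combining these estimates with Lemma~\ref{absorb}, where we use (3) with $j=0$ for \eqref{sharp} and with $j=1$ for \eqref{flat}, we obtain
\begin{equation}\label{bounds}
\|\mathcal N\|_{X^{s,-b'}}\leq C\tau^\theta+C_\tau N^{-1},\qquad\sum_{n\in\Gamma}\varrho^{\ell(n)}\|\mathcal K_nG_n\|_{X^{s,b}_{Nn}}\leq C_\tau N^{-\frac\delta2}.
\end{equation}
The Lipschitz constants obey the same bounds. For $\tau$ small and then $N$ large, \eqref{duhamel} shows that the right side of \eqref{system} is a contraction on $\mathcal B$. Its fixed point satisfies
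\begin{equation}\label{v}
\|v(2\tau)-e^{2i\tau\Delta}f\|_{H^s}\leq C\tau^\theta+C_\tau N^{-1}.
\end{equation}

\emph{Step 4: the high frequencies leave.} The bound \eqref{bounds} does not make $z_n$ small in $H^s$, because its norm is centered at $Nn$. To improve it, let
$$Z(t)=\sum_{n\in\Gamma}\|z_n\|_{X^{s,b}_{Nn}([t,\infty))}\leq1.$$
After time $\tau$ all the $w_q$ vanish, so every remaining monomial in $G_n$, $n\in\Gamma$, contains some $z_{n'}$ or its conjugate. Applying Lemma~\ref{multi} to extensions of the $z_{n'}$, we find
$$\|1_{[t,\infty)}G_n\|_{X^{s,-b'}_{Nn}}\lesssim Z(t)\qquad\text{for }t\geq\tau.$$
By Lemma~\ref{absorb}(4), $z_n=\mathcal K_n(1_{[t,\infty)}G_n)$ after time $t+C/N$. Hence $Z(t+C/N)\lesssim N^{-\delta}Z(t)$. Iterating a fixed number of times, we get $Z(2\tau)\lesssim N^{-s-1}$ for large $N$. Therefore $\sum_n\|z_n(2\tau)\|_{H^s}\lesssim N^{-1}$.

Together with \eqref{c} and \eqref{v}, this yields
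$$\|u(2\tau)-f-\zeta\|_{H^s}\leq\|e^{2i\tau\Delta}f-f\|_{H^s}+C\tau^\theta+C_\tau N^{-1}.$$
We take $t_1=2\tau$ small, and then $N$ large.
\end{proof}

\subsection{The case $d=p=1$}
We begin by making the state smooth.

\begin{lemma}\label{smooth}
Let $s\geq0$ and $u_0\in H^s(\T)$. For all sufficiently small $\tau>0$ there is a trajectory on $[0,\tau]$ from $u_0$ to a trigonometric polynomial.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\omega)$ of mean $1$ and $\varphi\in C_c^\infty((0,1))$ of integral $1$. Set
$$Hf=\tau^{-1}\varphi(t/\tau)\chi e^{it\Delta}f,\qquad\Lambda f=\int_0^\tau e^{-it\Delta}Hf\,dt.$$
In the Fourier basis, $\Lambda$ has entries $\chi_{j-k}\int\varphi(t)e^{i\tau(j^2-k^2)t}\,dt$, where $\chi_j$ are the Fourier coefficients of $\chi$. The diagonal entries equal $1$. If $|j|,|k|>K$ and $j\neq k$, then either $|j-k|>2K$ or $|j^2-k^2|>2K$. Let $P$ project onto the frequencies above $K$ in absolute value. By Schur's test, for $K=K(\tau)$ large, $P\Lambda P$ has an inverse on $PH^s$ of norm at most $2$.

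Let $\mathcal C_\tau=H(P\Lambda P)^{-1}P$, and in this proof take $b=\frac{11}{20}$. By Sobolev embedding in time,
$$\|\mathcal C_\tau f\|_{X^{s,b-1}}\lesssim\|\mathcal C_\tau f\|_{L_t^{20/19}H^s_x}\lesssim\tau^{-\frac1{20}}\|f\|_{H^s}.$$
Define
$$h(u)=-\mathcal C_\tau\Big(iu_0+\int_0^\tau e^{-it\Delta}F(u)\,dt\Big),\qquad\Phi(u)=\mathcal S\big(u_0,1_{[0,\tau]}F(u)+h(u)\big).$$
By \eqref{duhamel} and \eqref{tri},
$$\|\Phi(u)\|_{X^{s,b}}\lesssim\tau^{-\frac1{20}}\big(\|u_0\|_{H^s}+\tau^{\frac3{16}}\|u\|_{X^{s,b}}^3\big),$$
with the corresponding bound for differences. Since $\frac3{16}>\frac3{20}$, for small $\tau$ the map $\Phi$ is a contraction on a ball of radius $C\tau^{-1/20}\|u_0\|_{H^s}$. The choice of $h(u)$ gives $Pu(\tau)=0$ at the fixed point.
\end{proof}

Next we consider the cubic equation with a uniform force,
\begin{equation}\label{stark}\tag{$S_E$}
Lu=\mu|u|^2u+E(t)xu\qquad\text{on }[0,T]\times J.
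\end{equation}
Homogenization allows us to change $E$ by a small amount. It is important that this amount does not depend on $E$ or on the solution.

\begin{proposition}\label{force}
Let $a\in C_c^\infty((0,T))$ be real with $\|a\|_{C^3}\leq a_0(T)$, and let $E$ be smooth and real. Let $v$ be a smooth solution to $(S_{E-\mu(a^2)'})$. For every $\eta>0$ there is a smooth solution $u$ to \eqref{stark} with
$$u(0)=v(0),\qquad\|u(T)\|_{L^2(J)}\leq\|v(T)\|_{L^2(J)}+\eta.$$
\end{proposition}

\begin{proof}
We use the notation \eqref{G}. Multiplication by $\exp(-2i\mu N\int_0^ta^2)$ turns solutions to $Lu=\mathcal G(u)$ into solutions to \eqref{stark}. We construct an approximate solution to the former equation.

Let $\eps=N^{-1/2}$ and $U=w+Y$, where
$$w=\eps^{-1}Be^{i\phi},\qquad Y=V_0+\eps V_1e^{i\phi}+\eps^2\sum_{n\neq0,1}V_ne^{in\phi},$$
and the sum is finite. We have $2i\partial_xB+\mu a^2B=0$, as well as
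\begin{gather*}
L(fe^{in\phi})=e^{in\phi}\big[(n-n^2)\eps^{-4}+2in\eps^{-2}\partial_x+L\big]f,\\
(|U|^2-2Na^2)U=-|w|^2w+w^2\bar Y+2w|Y|^2+\bar wY^2+|Y|^2Y.
\end{gather*}
The terms of order $\eps^{-3}$ cancel, and we find
$$LU-\mathcal G(U)=R_0+\eps^{-1}R_1e^{i\phi}+\eps^{-2}\sum_{n\neq0,1}R_ne^{in\phi}.$$
Here the $R_n$ are polynomials in $\eps$, the amplitudes, their derivatives and their conjugates. At $\eps=0$ they are
\begin{equation}\label{R}
\begin{aligned}
R_0&=(L-Ex)V_0-\mu|V_0|^2V_0-4\mu\Re(\bar BV_1)V_0-\mu B^2\bar V_2,\\
R_1&=2i\partial_xV_1-\mu B^2\bar V_1-2\mu B|V_0|^2+(L-Ex)B,\\
R_2&=-2V_2-\mu B^2\bar V_0,\\
R_n&=(n-n^2)V_n\qquad(n\neq0,1,2).
\end{aligned}
\end{equation}
Write $V_1=e^{i\mu a^2x/2}(\beta_1+i\beta_2)$ with $\beta_1,\beta_2$ real. Then $\Re(\bar BV_1)=a\beta_1$, and
\begin{equation}\label{R1}
e^{-i\mu a^2x/2}R_1=i\big(2\partial_x\beta_1+a'\big)-\big(2\partial_x\beta_2+2\mu a^2\beta_1+2\mu a|V_0|^2+\rho\big),
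\end{equation}
where $\rho=\mu a^2a'x+\frac14a^5+Exa$ is real.

The system is therefore triangular. Take $\beta_1=-a'x/2$, $V_2=-\frac\mu2B^2\bar V_0$, and $V_n=0$ for $n\neq0,1,2$. Then $R_0=0$ becomes the homogenized equation
$$LV_0=\mu|V_0|^2V_0+\big(E-\mu(a^2)'\big)xV_0-\tfrac12a^4V_0.$$
It is solved by $V_0=\exp(\frac i2\int_0^ta^4)\,v$. Finally, $\beta_2$ is found from \eqref{R1} by integration from $x=0$. Denote this solution by $(V_{n,0})_n$.

Now take $V_n=\sum_{j=0}^7\eps^jV_{n,j}$. For $1\leq j\leq7$, the coefficient of $\eps^j$ in $(R_n)_n$ is the linearization of \eqref{R} at $(V_{n,0})_n$, applied to $(V_{n,j})_n$, plus a smooth source. The source is determined by the earlier coefficients and has finitely many nonzero components. We make this coefficient vanish in the same order as before.
\begin{enumerate}
\item The imaginary part of the linearization of \eqref{R1} determines $\beta_{1,j}$ by integration from $x=0$.
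\item The equations with $n\neq0,1$ are algebraic. They determine $V_{n,j}$ for $n\neq0,1,2$, and express $V_{2,j}$ in terms of $V_{0,j}$.
\item The equation with $n=0$ now reads $LV_{0,j}=c_1V_{0,j}+c_2\overline{V_{0,j}}+c_3$, with known smooth $c_1,c_2,c_3$. We extend these in $x$ to compactly supported smooth functions by a linear extension operator, and solve on the line with zero initial data.
\item The real part of the linearization of \eqref{R1} determines $\beta_{2,j}$ by integration from $x=0$.
\end{enumerate}
Near $t=0$ we have $a=0$, and the leading approximation is the exact solution $v$. By induction, all the sources and all $V_{n,j}$ with $j\geq1$ vanish there. So $U(0)=v(0)$ on $J$.

By construction, $LU-\mathcal G(U)=O(\eps^6)=O(N^{-3})$ on $[0,T]\times J$. Since $a(T)=0$, we also have $|U(T)|=|v(T)|+O(\eps)$ on $J$. Extend the $V_{n,j}$ smoothly to $[0,T]\times[-4,4]$, apply Lemma~\ref{stab} with $V=V_{0,0}$, and take $N$ large.
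\end{proof}

\begin{proposition}\label{sweep}
Let $d=p=1$, $f\in C^\infty(\T)$ and $T,\eps>0$. There is a smooth trajectory on $[0,T]$ that starts at $f$ and ends at a state of $L^2$ norm less than $\eps$.
\end{proposition}

\begin{proof}
After a translation, $\pi\in\omega$. Extend $f|_J$ to a function in $C_c^\infty(\R)$, and let $y$ be the global smooth solution to $Ly=\mu|y|^2y$ on the line with this initial value. For real $a_*\in C_c^\infty((0,T))$, put $k=\mu a_*^2$. The Avron--Herbst transformation \cite{AH}
$$v(t,x)=\exp\Big(ik(t)x-i\int_0^tk^2\Big)\,y\Big(t,x-2\int_0^tk\Big)$$
gives a solution to $(S_{-k'})$ with $v(0)=f$ on $J$. Since $y(T)\in L^2(\R)$, we can fix $a_*$ with $\int a_*^2$ so large that $\|v(T)\|_{L^2(J)}<\eps/2$.

Choose $n$ so large that $a=n^{-1/2}a_*$ satisfies $\|a\|_{C^3}\leq a_0(T)$. Let $E_j=-j\mu(a^2)'$, so that $E_n=-k'$ and $E_0=0$. Apply Proposition~\ref{force} with $\eta=\eps/(2n)$ and $E=E_{n-1},\dots,E_0$ in turn. We obtain a smooth solution to $Lu=\mu|u|^2u$ on $[0,T]\times J$ with $u(0)=f$ and $\|u(T)\|_{L^2(J)}<\eps$.

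Take $\chi\in C_c^\infty((-\pi,\pi))$ with $0\leq\chi\leq1$ such that $1-\chi$, viewed on $\T$, is supported in $\omega$. The function
$$\chi u+(1-\chi)(1-t/T)f$$
is smooth on $[0,T]\times\T$ and solves the equation with $h=0$ off the support of $1-\chi$. It is the required trajectory.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T_0=\min\{1,T/4\}$. Let $\delta_0$ be the constant for time $T_0$ in Lemma~\ref{small} if $pd\geq2$, and in Theorem~\ref{laurent} if $d=p=1$.

Suppose $pd\geq2$. Choose a trigonometric polynomial $\sum_{j=1}^n\zeta_je^{ik_j\cdot x}$ within $\delta_0/2$ of $-u_0$ in $H^s$. Apply Proposition~\ref{kick} once for each term, with $\eps=\min\{\delta_0/2,T_0\}/n$, starting each time from the state just reached. This gives a trajectory of duration less than $T_0$ from $u_0$ to a state of $H^s$ norm less than $\delta_0$.

Suppose $d=p=1$. Lemma~\ref{smooth} and Proposition~\ref{sweep} give a trajectory of duration less than $T_0$ from $u_0$ to a smooth state of $L^2$ norm less than $\delta_0$.

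In both cases we reach $0$ after a further time $T_0$, and we stay there until time $T/2$. The same construction gives a trajectory $u^*$ on $[0,T/2]$ from $\bar u_1$ to $0$. On $[T/2,T]$ we continue with $\overline{u^*(T-t)}$, which ends at $u_1$.
\end{proof}

\section{Applications}

\subsection{Polynomial nonlinearities}
Theorem~\ref{main} remains true for the nonlinearity $\Pi(|u|^2)u$, where $\Pi$ is any real polynomial of degree $p\geq1$. This includes the cubic--quintic equation.

Indeed, multiplying $u$ by a constant and by $e^{i\Pi(0)t}$, we may assume that $\Pi(0)=0$ and that the leading coefficient is $\mu=\pm1$. If $p=1$ there is nothing more to prove. If $p\geq2$, then Lemma~\ref{multi} covers every term of the nonlinearity, so Lemma~\ref{small} still holds. In Proposition~\ref{kick} we keep the definition of $c$ and add the monomials of lower degree to $F_n$. Such a monomial with $m$ factors $v$ or $z_{n'}$ has at most $2p-m$ factors $w_q$. It therefore obeys all the bounds of Steps 3 and 4, including the bound on $F_0^\flat-Lc$.

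\subsection{Boundary control}
Let $\Omega\subset\R^d$ be a bounded smooth domain, let $s$ be as in Theorem~\ref{main}, and let $T>0$. For all $u_0,u_1\in H^s(\Omega)$ there is $u\in C([0,T];H^s(\Omega))$ with
$$i\partial_tu+\Delta u=\mu|u|^{2p}u\quad\text{in }(0,T)\times\Omega,\qquad u(0)=u_0,\qquad u(T)=u_1.$$
For $s>\frac12$, the trace of $u$ on $\partial\Omega$ serves as a Dirichlet control. Local results of this kind were obtained in \cite{RZ2}.

To see this, use the scaling $u\mapsto\lambda^{1/p}u(\lambda^2t,\lambda x)$ to arrange that $\overline\Omega\subset(-\pi,\pi)^d$. Extend $u_0$ and $u_1$ to $H^s(\T^d)$, apply Theorem~\ref{main} with $\omega=\T^d\setminus\overline\Omega$, and restrict the trajectory to $\Omega$.

\end{document}
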